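\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Simple spectrum with discrete disorder]{Simple spectrum and controllability of Anderson models with discrete disorder}
\author{Claude}
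\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spectral multiplicities for the Anderson model on $\Z^d$ when the single-site distribution has atoms. For every nonconstant iid potential and in every dimension, we prove that almost surely every eigenvalue of finite multiplicity is simple. Consequently, the spectrum is simple wherever Anderson localization holds. This includes the known localization regimes of the Anderson--Bernoulli model on $\Z^2$ and $\Z^3$, which lie outside the simplicity theorems of Simon and of Jak\v{s}i\'c and Last. The result extends to singular continuous spectrum of finite multiplicity and to general random rank-one perturbations. The proof combines auxiliary random signs with a dimension-free small ball inequality for subspaces indexed by the discrete cube. As an application, we show that the localized part of the system is controllable from a single input.
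\end{abstract}

\maketitle

\section{Introduction}

Let $(V_x)_{x\in\Z^d}$ be independent real random variables. The Anderson model is the self-adjoint operator
\begin{equation}\label{eq:anderson}
 H=-\Delta+V,\qquad (\Delta\psi)(x)=\sum_{|y-x|=1}\big(\psi(y)-\psi(x)\big),
\end{equation}
on $\ell^2(\Z^d)$. Suppose first that the $V_x$ have no atoms. If $E$ is a multiple eigenvalue and some eigenfunction is nonzero at $x$, then another eigenfunction vanishes at $x$. The latter is unaffected by the value of $V_x$, so $E$ lies in a countable set determined by the other sites. For each $E$ in this set, at most one value of $V_x$ admits an eigenfunction that is nonzero at $x$. It follows that almost surely all eigenvalues are simple.

When $V_x$ takes only two values, the exceptional value may be one of them, and this argument gives nothing. Moreover, the lattice has many symmetries, and a Bernoulli potential respects all of them on arbitrarily large boxes. It is nevertheless natural to expect that an exact degeneracy never occurs.

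For regular distributions the question is well understood. Simon \cite{Simon} treated intervals of pure point spectrum, and Jak\v{s}i\'c and Last \cite{JL} treated the whole singular spectrum.

\begin{theorem}[\cite{JL,Simon}]\label{thm:known}
If the $V_x$ are iid with an absolutely continuous distribution, then almost surely the singular spectrum of $H$ is simple.
\end{theorem}

Klein and Molchanov \cite{KM} gave another proof for rapidly decaying eigenfunctions, based on the Minami estimate, and Naboko, Nichols and Stolz \cite{NNS} studied perturbations of higher rank. These works also require a density. For discrete distributions the closest result we know is due to Imbrie \cite{Imbrie}, who proved localization and level spacing estimates at strong disorder when $V_x$ is uniform on a sufficiently large number of points. Localization for Bernoulli potentials has been established on $\Z^2$ and $\Z^3$ \cite{DS,Li,LZ}, but to our knowledge simplicity has remained open in this case for every $d\geq2$.

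Finite random matrices with discrete entries are known to have simple spectrum with high probability. This was shown by Tao and Vu \cite{TV} in the symmetric case, and Luh and O'Rourke \cite{LO} obtained an exponentially small failure probability for iid matrices. In those models each index carries a whole random row. In the Anderson--Bernoulli model it carries a single bit, and we need a failure probability of exactly zero. The aim of this paper is to prove simplicity in this setting.

\subsection{Notation}

Throughout, $X$ is a countable set and $(\delta_x)_{x\in X}$ is the standard basis of $\ell^2(X)$. The inner product is linear in its second argument. We also write $\ip{f}{\psi}$ when $f$ is finitely supported and $\psi$ is an arbitrary function on $X$, and $f^\perp$ denotes the kernel of this functional. The operator $\psi\mapsto\ip{\varphi}{\psi}\varphi$ is written $\varphi\varphi^*$. An eigenfunction always belongs to $\ell^2(X)$.

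For a vertex $\sigma$ of the cube $\{0,1\}^D$ and $j\in D$, we let $\sigma^j$ be the vertex obtained by changing the $j$th coordinate, and we call $\sigma$ and $\sigma^j$ adjacent. The smallest eigenvalue of a Hermitian matrix $\Gamma$ is $\lambda_{\min}(\Gamma)$.

\subsection{Eigenvalue results}

We impose only the following condition on a family $(\omega_j)$ of real random variables.

\begin{assumption}\label{assump:main}
The $\omega_j$ are independent, and there is a constant $\kappa>0$ such that $\Prob(\omega_j=a)\leq1-\kappa$ for all $j$ and all $a\in\R$.
\end{assumption}

\begin{remark}
Every nonconstant iid family satisfies Assumption \ref{assump:main}. The assumption is preserved when each variable is shifted by a constant or multiplied by a nonzero constant. Arbitrary background potentials and decaying disorder are therefore allowed, and no moments are needed.
\end{remark}

\begin{theorem}\label{thm:eig}
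Let $d\geq1$, and let $(V_x)_{x\in\Z^d}$ satisfy Assumption \ref{assump:main}. Then almost surely every eigenvalue of $H$ of finite multiplicity is simple.
\end{theorem}

A very weak form of decay is enough to make the multiplicity finite.

\begin{corollary}\label{cor:decay}
In the setting of Theorem \ref{thm:eig}, almost surely the following holds. If every eigenfunction $\psi$ with eigenvalue $E$ satisfies
\begin{equation}\label{eq:decay}
 \sum_{x\in\Z^d}\log(2+|x|)\,|\psi(x)|^2<\infty,
\end{equation}
then the eigenvalue $E$ is simple.
\end{corollary}

We say that $H$ is \emph{localized} in an interval $I$ if its spectrum in $I$ is pure point and all eigenfunctions with eigenvalue in $I$ satisfy \eqref{eq:decay}. Exponential localization is a special case.

Let the $V_x$ be iid and uniform on $\{0,\lambda\}$, where $\lambda>0$. Ding and Smart \cite{DS} for $d=2$, and Li and Zhang \cite{LZ} for $d=3$, proved that there is $\varepsilon=\varepsilon(\lambda)>0$ such that, almost surely, every polynomially bounded solution of $H\psi=E\psi$ with $E\in[0,\varepsilon]$ decays exponentially. In particular, $H$ is localized in $[0,\varepsilon]$, and we obtain the following.

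\begin{corollary}\label{cor:bernoulli}
For the Anderson--Bernoulli model on $\Z^2$ or $\Z^3$, almost surely the spectrum in $[0,\varepsilon]$ is simple.
\end{corollary}

Corollary \ref{cor:decay} applies in the same way to the strong disorder regime of \cite{Li}, and to any other regime in which localization is established.

\subsection{Singular spectrum}\label{sec:singular}

Our argument is not restricted to eigenvalues. Let $B$ be a self-adjoint operator on $\ell^2(X)$, and let $\Pi$ be its projection-valued spectral measure restricted to the singular subspace, that is, to the sum of the pure point and singular continuous subspaces. A property holds for \emph{$\Pi$-almost every} $E$ if it holds outside a Borel set $Z$ with $\Pi(Z)=0$. Such a property holds at every eigenvalue.

A finite Borel measure $\nu$ \emph{dominates} $\Pi$ if $\nu(Z)=0$ implies $\Pi(Z)=0$. Given such a measure, define
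\begin{equation}\label{eq:M}
 M(E)_{xy}=\frac{d\ip{\delta_x}{\Pi(\cdot)\delta_y}}{d\nu}(E),\qquad
 S(E)=\{M(E)f: f\text{ finitely supported}\}.
\end{equation}
The matrix $M(E)$ is positive semidefinite for $\nu$-almost every $E$. For $\Pi$-almost every $E$, changing $\nu$ multiplies $M(E)$ by a positive scalar. We call $S(E)$ the \emph{generalized eigenspace}. Its dimension is the multiplicity of the singular spectrum at $E$. If $E$ is an eigenvalue of finite multiplicity, then $M(E)$ is a multiple of the eigenprojection and $S(E)$ is the usual eigenspace.

\begin{theorem}\label{thm:singular}
In the setting of Theorem \ref{thm:eig}, almost surely $\dim S(E)\in\{1,\infty\}$ for $\Pi$-almost every $E$.
\end{theorem}

On a strip the multiplicity is always finite, and we recover the full conclusion of Theorem \ref{thm:known}.

\begin{corollary}\label{cor:strip}
Let $G$ be a finite graph, and let $H=-\Delta+V$ on the product graph $\Z\times G$, where $V$ satisfies Assumption \ref{assump:main}. Then almost surely the singular spectrum of $H$ is simple.
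\end{corollary}

All of these results come from one theorem on rank-one perturbations.

\begin{definition}\label{def:type}
Let $(\varphi_j)_{j\in J}$ be a countable family of finitely supported vectors in $\ell^2(X)$, and let $I_j\subset\R$ be Borel sets. A family of self-adjoint operators $H(\omega)$, $\omega\in\prod_jI_j$, is of \emph{Anderson type} if the matrix entries of its resolvent are Borel in $\omega$ and
\[
 H(\omega')=H(\omega)+(\omega_j'-\omega_j)\varphi_j\varphi_j^*
\]
whenever $\omega$ and $\omega'$ differ only in the $j$th coordinate. The \emph{support} of a space $S$ of functions on $X$ is
\[
 \supp S=\{j\in J: S\not\subset\varphi_j^\perp\}.
\]
\end{definition}

\begin{theorem}\label{thm:general}
Let $H(\omega)$ be of Anderson type, and let $(\omega_j)_{j\in J}$ satisfy Assumption \ref{assump:main}. Then almost surely $\supp S(E)$ is finite for $\Pi$-almost every $E$ with $2\leq\dim S(E)<\infty$.
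\end{theorem}

\begin{remark}
Neither exception can be removed in this generality. Take $H=V$ with $V$ an iid Bernoulli potential. If $X$ has two points, there is a double eigenvalue with positive probability. If $X$ is infinite, there are eigenvalues of infinite multiplicity and infinite support.
\end{remark}

\begin{corollary}\label{cor:conductance}
Let $d\geq2$, and let $(\omega_e)$ be uniformly bounded positive weights on the edges of $\Z^d$ that satisfy Assumption \ref{assump:main}. Then the conclusion of Theorem \ref{thm:singular} holds for the random conductance operator
\[
 (H\psi)(x)=\sum_{|y-x|=1}\omega_{\{x,y\}}\big(\psi(x)-\psi(y)\big).
\]
\end{corollary}

\begin{remark}
We expect that the singular spectrum of \eqref{eq:anderson} never has infinite multiplicity when $V$ is iid and nonconstant. We do not prove this outside the localized regime. We also do not show that the particular vector $\delta_0$ is cyclic, as is known for absolutely continuous distributions \cite{JL,Simon}, and we obtain no quantitative bound on eigenvalue spacings.
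\end{remark}

\subsection{Connection to control theory}

Consider the system $i\dot\psi=H\psi+u(t)b$, with a fixed input vector $b$ and a scalar control $u$. The states reachable from $0$ are dense in the cyclic subspace of $b$. Accordingly, we call $(H,b)$ \emph{controllable on $I$} if the spectral projection of $b$ onto $I$ is cyclic for the part of $H$ in $I$.

For pure point spectrum, this holds exactly when no eigenfunction with eigenvalue in $I$ is orthogonal to $b$. This is the Popov--Belevitch--Hautus test used in \cite{LO}. A single multiple eigenvalue therefore rules out every input. Our results remove that obstruction.

\begin{corollary}\label{cor:control}
In the setting of Theorem \ref{thm:eig}, suppose that $H$ is almost surely localized in $I$. Let $(a_x)$ be a square summable family of nonzero real numbers, and let $b_x=\xi_xa_x$, where the $\xi_x$ are iid uniform signs independent of $V$. Then almost surely $(H,b)$ is controllable on $I$.
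\end{corollary}

\subsection{Overview and outline}

Our symmetrization step resembles one in \cite{LO}, which builds on \cite{OT}. There one introduces auxiliary random signs that preserve the law of the matrix. After conditioning on the matrix, an exact relation for an eigenvector becomes a small ball event for the signs. This event is unlikely because eigenvectors have no arithmetic structure.

In \cite{LO} the signs act by conjugation, which leaves the potential of an Anderson model unchanged. Our signs instead choose, at each site, between two independent copies of the potential. The only structural input we need is that generalized eigenfunctions have infinite support. However, the eigenspaces now depend nonlinearly on the signs, so the Littlewood--Offord inequality has to be replaced.

Section \ref{sec:structure} records the effect of a rank-one perturbation on a generalized eigenspace. Section \ref{sec:cube} contains the main new ingredient, a small ball inequality for families of subspaces indexed by the cube. Antichain inequalities entered the Anderson--Bernoulli problem through the work of Bourgain and Kenig \cite{BK}, and they were combined with Bernoulli decompositions of general distributions in \cite{AGKW}. The version used in \cite{DS,LZ} needs a quantitative unique continuation principle. Our inequality does not depend on the dimension of the cube or on the size of the supports, which is why no such principle is required.

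In Section \ref{sec:signs} we introduce the signs and prove Theorem \ref{thm:general}. The remaining results are deduced in Section \ref{sec:complete}, and measurability is checked in Appendix \ref{app:meas}.

\section{Structure of Generalized Eigenspaces}\label{sec:structure}

\subsection{Rank-one perturbations}

Let $M$ be a positive semidefinite matrix indexed by $X$, let $S$ be the span of its columns, and let $\varphi$ be finitely supported. Define
\[
 M^{\varphi}=M-\frac{(M\varphi)(M\varphi)^*}{\ip{\varphi}{M\varphi}}\quad\text{if }\ip{\varphi}{M\varphi}>0,
 \qquad M^\varphi=M\quad\text{otherwise}.
\]
The matrix $M-M^\varphi$ is positive semidefinite and has rank at most one. By the Cauchy--Schwarz inequality, $S\subset\varphi^\perp$ if and only if $\ip{\varphi}{M\varphi}=0$. Moreover,
\begin{equation}\label{eq:columns}
 \text{the columns of $M^\varphi$ span $S\cap\varphi^\perp$.}
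\end{equation}
Indeed, each column of $M^\varphi$ lies in $S\cap\varphi^\perp$, and $M^\varphi f=Mf$ whenever $Mf\in\varphi^\perp$.

We use the theorem of Aronszajn and Donoghue (see \cite[Chapter 12]{Trace}): if $B$ is self-adjoint and $t\neq0$ is real, then the singular parts of the spectral measures of $\varphi$ for $B$ and for $B+t\varphi\varphi^*$ are mutually singular.

\begin{lemma}\label{lem:rankone}
Let $B'=B+t\varphi\varphi^*$, where $t\neq0$ is real and $\varphi$ is finitely supported. Let $\nu$ dominate the singular spectral measures $\Pi$ and $\Pi'$ of both operators, and let $M$ and $M'$ be the matrices in \eqref{eq:M}. Then, for $\nu$-almost every $E$,
\[
 M(E)^\varphi=M'(E)^\varphi\qquad\text{and}\qquad
 \ip{\varphi}{M(E)\varphi}\,\ip{\varphi}{M'(E)\varphi}=0.
\]
\end{lemma}

\begin{proof}
The second identity is the Aronszajn--Donoghue theorem. For the first, let $\mathcal C$ be the cyclic subspace of $\varphi$ for $B$. It reduces both operators, and they agree on $\mathcal C^\perp$. By symmetry, $\mathcal C$ is also the cyclic subspace of $\varphi$ for $B'$.

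Write $\delta_x=h_x(B)\varphi+r_x$, where $r_x\in\mathcal C^\perp$ and $h_x$ is square integrable for the spectral measure of $\varphi$. Put $m(E)=\ip{\varphi}{M(E)\varphi}$. For $\nu$-almost every $E$,
\[
 M_{xy}=\overline{h_x}h_y\,m+\frac{d\ip{r_x}{\Pi(\cdot)r_y}}{d\nu},
 \qquad (M\varphi)(x)=\overline{h_x}\,m.
\]
Hence $(M^\varphi)_{xy}$ is the density of $\ip{r_x}{\Pi(\cdot)r_y}$. This measure is the same for $B$ and $B'$.
\end{proof}

\subsection{Support and dimension}

The next two lemmas are deterministic.

\begin{lemma}\label{lem:support}
Let $H=-\Delta+V$ on $\Z^d$ or on $\Z\times G$, with any real potential, and take $\varphi_x=\delta_x$. For $\Pi$-almost every $E$, the space $S(E)$ is nonzero and has infinite support. On $\Z\times G$, its dimension is at most $2|G|$.
\end{lemma}

\begin{proof}
The set where $M(E)=0$ is $\Pi$-null. The vector $H\delta_x$ is finitely supported, and
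\[
 \ip{H\delta_x}{\Pi(dE)\delta_y}=E\,\ip{\delta_x}{\Pi(dE)\delta_y}.
\]
Thus, for almost every $E$, each $\psi\in S(E)$ solves $H\psi=E\psi$ pointwise.

Suppose that a nonzero solution has finite support, and let $x$ be a point of the support with maximal first coordinate. Let $x'$ be the neighbor of $x$ with larger first coordinate. Then $\psi$ vanishes at $x'$ and at all neighbors of $x'$ other than $x$. The equation at $x'$ gives $\psi(x)=0$, a contradiction.

On $\Z\times G$, a solution is determined by its values on $\{0,1\}\times G$.
\end{proof}

\begin{lemma}\label{lem:baire}
A closed subspace $S\subset\ell^2(\Z^d)$ all of whose elements satisfy \eqref{eq:decay} is finite dimensional.
\end{lemma}

\begin{proof}
The set of $\psi\in S$ for which the sum in \eqref{eq:decay} is at most $n$ is compact in $\ell^2(\Z^d)$. These sets cover $S$, so by the Baire category theorem one of them has nonempty interior in $S$. Thus $S$ is locally compact.
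\end{proof}

\section{A Small Ball Inequality on the Cube}\label{sec:cube}

In this section $D$ is a finite set and $(\varphi_j)_{j\in D}$ are finitely supported vectors. Supports are taken inside $D$.

\begin{definition}\label{def:admissible}
A family $(S_\sigma)_{\sigma\in\{0,1\}^D}$ of spaces of functions on $X$ is \emph{admissible} if, for all $\sigma$ and $j$, we have
\[
 S_\sigma\cap\varphi_j^\perp=S_{\sigma^j}\cap\varphi_j^\perp,
\]
and at least one of $S_\sigma$ and $S_{\sigma^j}$ is contained in $\varphi_j^\perp$.
\end{definition}

An admissible family obeys two rules:
\begin{align}
 j\in\supp S_\sigma&\quad\Longrightarrow\quad S_{\sigma^j}=S_\sigma\cap\varphi_j^\perp,\label{eq:down}\\
 j\notin\supp S_\sigma&\quad\Longrightarrow\quad S_\sigma\subset S_{\sigma^j}.\label{eq:up}
\end{align}
So changing a coordinate in the support lowers the dimension by one. This alone does not prevent most vertices from having the same dimension, because many different changes could lead to the same vertex. We show that when this happens, there are also many vertices at which the dimension is higher.

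\begin{proposition}\label{prop:cube}
Let $(S_\sigma)$ be admissible, and let $1\leq k<\infty$. Let $\KK$ be any set of vertices $\sigma$ with $\dim S_\sigma=k$ and $\supp S_\sigma\neq\emptyset$. Let $\KK^\pm$ be the set of vertices $\tau$ that are adjacent to a vertex of $\KK$ and satisfy $\dim S_\tau=k\pm1$. Then
\[
 |\KK|\leq2|\KK^-|+|\KK^+|.
\]
\end{proposition}

\begin{proof}
Write $m(\sigma)=|\supp S_\sigma|$. For $\tau\in\KK^-$, set
\[
 N(\tau)=\{i\in D:\tau^i\in\KK\},\qquad w(\tau)=\sum_{i\in N(\tau)}\frac1{m(\tau^i)}.
\]
By \eqref{eq:down} and \eqref{eq:up}, a vertex $\sigma\in\KK$ satisfies $\sigma^i\in\KK^-$ exactly when $i\in\supp S_\sigma$. In particular, $i\in\supp S_{\tau^i}$ for all $i\in N(\tau)$, and
\begin{equation}\label{eq:first}
 \sum_{\tau\in\KK^-}w(\tau)=|\KK|.
\end{equation}

We now bound the second moment
\begin{equation}\label{eq:second}
 \sum_{\tau\in\KK^-}w(\tau)^2=\sum_{\tau\in\KK^-}\ \sum_{i,j\in N(\tau)}\frac1{m(\tau^i)\,m(\tau^j)}.
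\end{equation}
Call a triple $(\tau,i,j)$ in this sum \emph{linked} if $j\in\supp S_{\tau^i}$. Triples with $i=j$ are linked.

Suppose that $(\tau,i,j)$ is not linked, and let $\rho=(\tau^i)^j$. By \eqref{eq:up}, we have $S_{\tau^i}\subset S_\rho$, so $i\in\supp S_\rho$. Since $\rho^i=\tau^j$, rule \eqref{eq:down} gives
\[
 S_{\tau^j}=S_\rho\cap\varphi_i^\perp.
\]
It follows that $\dim S_\rho=k+1$, so $\rho\in\KK^+$. It also follows that $i\notin\supp S_{\tau^j}$, so being linked is symmetric in $i$ and $j$. Finally, $S_{\tau^i}$ and $S_{\tau^j}$ are distinct hyperplanes of $S_\rho$, so they span it. Therefore
\begin{equation}\label{eq:supports}
 m(\rho)\leq m(\tau^i)+m(\tau^j)=m(\rho^j)+m(\rho^i).
\end{equation}

\medskip
\noindent{\bf Case I: linked triples.}
By symmetry, at the cost of a factor $2$ we may restrict the sum to triples with $m(\tau^j)\geq m(\tau^i)$. For fixed $\tau$ and $i$, there are at most $m(\tau^i)$ choices of $j$, and each has $1/m(\tau^j)\leq1/m(\tau^i)$. Hence the linked triples contribute at most
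\[
 2\sum_{\tau\in\KK^-}\sum_{i\in N(\tau)}\frac1{m(\tau^i)}=2|\KK|
\]
to \eqref{eq:second}.

\medskip
\noindent{\bf Case II: unlinked triples.}
We group these triples according to the vertex $\rho\in\KK^+$. Given $\rho$, the pair $(i,j)$ determines $\tau$. The set $\mathcal P$ of pairs that occur is symmetric, and each $(i,j)\in\mathcal P$ satisfies
\[
 i\in\supp S_\rho,\qquad j\in\supp S_{\tau^j}=\supp S_{\rho^i}.
\]
By \eqref{eq:supports},
\[
 \sum_{(i,j)\in\mathcal P}\frac1{m(\rho^i)m(\rho^j)}
 \leq\frac1{m(\rho)}\sum_{(i,j)\in\mathcal P}\Big(\frac1{m(\rho^i)}+\frac1{m(\rho^j)}\Big)
 =\frac2{m(\rho)}\sum_{(i,j)\in\mathcal P}\frac1{m(\rho^i)}.
\]
There are at most $m(\rho)$ choices of $i$, and for each of them at most $m(\rho^i)$ choices of $j$. The right-hand side is therefore at most $2$. So the unlinked triples contribute at most $2|\KK^+|$ to \eqref{eq:second}.

\medskip
Combining the two cases with \eqref{eq:first} and the Cauchy--Schwarz inequality gives
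\[
 |\KK|^2\leq2|\KK^-|\big(|\KK|+|\KK^+|\big).
\]
Solving this quadratic inequality, we obtain
\[
 |\KK|\leq|\KK^-|+\sqrt{|\KK^-|^2+2|\KK^-||\KK^+|}\leq2|\KK^-|+|\KK^+|.\qedhere
\]
\end{proof}

\section{Random Signs and Spectral Multiplicity}\label{sec:signs}

Fix an integer $k\geq2$. The singular spectrum moves when the potential changes, so we cannot work at a single energy. Instead, we integrate Proposition \ref{prop:cube} over all energies, with suitable weights.

Let $B$ be self-adjoint, with $\Pi$, $\nu$, $M$ and $S$ as in Section \ref{sec:singular}. For $g=(g_1,\dots,g_k)\in\ell^2(X)^k$, define the positive semidefinite $k\times k$ matrix
\[
 \Gamma(E)=\left(\frac{d\ip{g_a}{\Pi(\cdot)g_b}}{d\nu}(E)\right)_{a,b=1}^k.
\]
If the $g_a$ are finitely supported, its entries are $\ip{g_a}{M(E)g_b}$. For a finite set $D\subset J$, put
\begin{align*}
 U(B,g)&=\int\1\{\dim S(E)=k,\ |\supp S(E)|=\infty\}\,\lambda_{\min}(\Gamma(E))\,d\nu(E),\\
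 U_D(B,g)&=\int\1\{\dim S(E)=k,\ D\cap\supp S(E)\neq\emptyset\}\,\lambda_{\min}(\Gamma(E))\,d\nu(E),\\
 Q(B,g)&=\int\1\{\dim S(E)\neq k\}\,\tr\Gamma(E)\,d\nu(E).
\end{align*}
These quantities do not depend on $\nu$, and they lie between $0$ and $\sum_a\|g_a\|^2$. The measure $\ip{f}{\Pi(\cdot)f'}$ has total variation at most $\|f\|\|f'\|$. Hence $\Gamma$ depends continuously on $g$ as an element of $L^1(\nu)$, and all three quantities are continuous in $g$.

We will show that $U\leq2Q$ almost surely, for all $g$ simultaneously. If there were spectrum of multiplicity $k$ with infinite support, we could then choose $g$ to violate this inequality.

\subsection{Finitely many signs}

\begin{proposition}\label{prop:finite}
Let $B$ be self-adjoint, let $D\subset J$ be finite, and let $(t_j)_{j\in D}$ be nonzero real numbers. For $\sigma\in\{0,1\}^D$, put
\[
 B_\sigma=B+\sum_{j\in D}\sigma_jt_j\varphi_j\varphi_j^*.
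\]
If $g_1,\dots,g_k$ are finitely supported, then
\[
 \sum_\sigma U_D(B_\sigma,g)\leq2\sum_\sigma Q(B_\sigma,g).
\]
\end{proposition}

\begin{proof}
Choose one measure $\nu$ that dominates the singular spectral measures of all the $B_\sigma$. By Lemma \ref{lem:rankone} and \eqref{eq:columns}, for $\nu$-almost every $E$ the family $S_\sigma=S_\sigma(E)$ is admissible, and
\begin{equation}\label{eq:schur}
 M_{\sigma^j}=M_\sigma^{\varphi_j}\qquad\text{whenever }j\in D\cap\supp S_\sigma.
\end{equation}
Fix such an $E$. For $s>0$, let
\begin{align*}
 \KK_s&=\{\sigma:\dim S_\sigma=k,\ D\cap\supp S_\sigma\neq\emptyset,\ \lambda_{\min}(\Gamma_\sigma)>s\},\\
 \mathcal B_s&=\{\sigma:\dim S_\sigma\neq k,\ \tr\Gamma_\sigma>s\}.
\end{align*}
We claim that $\KK_s^-$ and $\KK_s^+$ are contained in $\mathcal B_s$.

Let $\sigma\in\KK_s$, and suppose first that $\tau=\sigma^j$ has $\dim S_\tau=k-1$. Then $j\in\supp S_\sigma$ by \eqref{eq:up}. By \eqref{eq:schur}, the matrix $\Gamma_\sigma-\Gamma_\tau$ has rank at most one. Since $k\geq2$, its kernel contains a unit vector $c\in\C^k$, and
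\[
 \tr\Gamma_\tau\geq\ip{c}{\Gamma_\tau c}=\ip{c}{\Gamma_\sigma c}>s.
\]
Suppose next that $\dim S_\tau=k+1$. Then $j\in\supp S_\tau$ by \eqref{eq:up}, so \eqref{eq:schur} shows that $\Gamma_\tau-\Gamma_\sigma$ is positive semidefinite. Again $\tr\Gamma_\tau>s$, which proves the claim.

The sets $\KK_s^-$ and $\KK_s^+$ are disjoint, so Proposition \ref{prop:cube} gives $|\KK_s|\leq2|\mathcal B_s|$. Integrating over $s\in(0,\infty)$, and then over $E$ with respect to $\nu$, proves the proposition.
\end{proof}

\subsection{Symmetrization}

We now pass from an average over the cube to an almost sure statement.

\begin{proposition}\label{prop:as}
In the setting of Theorem \ref{thm:general}, almost surely
\[
 U(H(\omega),g)\leq2Q(H(\omega),g)\qquad\text{for all }g\in\ell^2(X)^k.
\]
\end{proposition}

\begin{proof}
By continuity and separability, it suffices to treat one fixed $g$ with finitely supported entries. We abbreviate $U(H(\omega),g)$ to $U(\omega)$, and similarly for $U_D$ and $Q$.

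Let $\Lambda\subset J$ be finite, and let $F$ be a bounded nonnegative Borel function of $(\omega_j)_{j\in\Lambda}$. Let $\widetilde\omega$ be an independent copy of $\omega$. For a finite set $D\subset J\setminus\Lambda$, put
\[
 D'=\{j\in D:\omega_j\neq\widetilde\omega_j\}.
\]
Given $\sigma\in\{0,1\}^D$, exchange $\omega_j$ and $\widetilde\omega_j$ at every $j$ with $\sigma_j=1$, and call the resulting pair $(\omega[\sigma],\widetilde\omega[\sigma])$. This operation preserves the law of the pair, and it changes neither $F$ nor $D'$. Moreover,
\[
 H(\omega[\sigma])=H(\omega)+\sum_{j\in D'}\sigma_j(\widetilde\omega_j-\omega_j)\varphi_j\varphi_j^*.
\]
Conditionally on $(\omega,\widetilde\omega)$, we may therefore apply Proposition \ref{prop:finite} to the set $D'$. This gives
\begin{align}
 \E\big[F\,U_{D'}(\omega)\big]
 &=\E\Big[F\,2^{-|D|}\sum_\sigma U_{D'}(\omega[\sigma])\Big]\notag\\
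 &\leq2\,\E\Big[F\,2^{-|D|}\sum_\sigma Q(\omega[\sigma])\Big]
 =2\,\E\big[F\,Q(\omega)\big].\label{eq:swap}
\end{align}

Now condition on $\omega$ alone. The events $\{j\in D'\}$, $j\in D$, are then independent, and each has probability at least $\kappa$ by Assumption \ref{assump:main}. By Fubini's theorem,
\[
 \E\big[U_{D'}(\omega)\mid\omega\big]\geq
 \int\1\{\dim S(E)=k\}\Big(1-(1-\kappa)^{|D\cap\supp S(E)|}\Big)\lambda_{\min}(\Gamma(E))\,d\nu(E).
\]
Let $D$ increase to $J\setminus\Lambda$. If $\supp S(E)$ is infinite, the factor in parentheses increases to $1$. Monotone convergence and \eqref{eq:swap} thus give
\[
 \E\big[F\,U(\omega)\big]\leq2\,\E\big[F\,Q(\omega)\big].
\]
Since $F$ was arbitrary, $\E[\,2Q-U\mid(\omega_j)_{j\in\Lambda}]\geq0$ almost surely. Let $\Lambda$ increase to $J$. By the martingale convergence theorem, $2Q-U\geq0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
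Fix $\omega$ for which Proposition \ref{prop:as} holds for every $k\geq2$. Suppose that, for some $k\geq2$, the set
\[
 Z=\{E:\dim S(E)=k,\ |\supp S(E)|=\infty\}
\]
has positive $\nu$-measure. A positive semidefinite matrix of rank $k$ has a positive definite principal submatrix of order $k$. Since $X$ is countable, there are points $x_1,\dots,x_k\in X$ and a Borel set $Z'\subset Z$ with $\nu(Z')>0$ on which $(M(E)_{x_ax_b})_{a,b=1}^k$ is positive definite.

Take $g_a=\Pi(Z')\delta_{x_a}$. Then $\Gamma(E)$ equals this submatrix for almost every $E\in Z'$, and it vanishes for almost every $E\notin Z'$. Hence $U(H(\omega),g)>0$ and $Q(H(\omega),g)=0$. This contradicts Proposition \ref{prop:as}.
\end{proof}

\section{Proofs of the Main Results and Controllability}\label{sec:complete}

\subsection{Lattice models}

The operators $-\Delta+V$ on $\Z^d$ and on $\Z\times G$ are of Anderson type, with $J=X$ and $\varphi_x=\delta_x$. Indeed, the finitely supported vectors form a common core, so the resolvent depends strongly continuously on $V$ in the product topology.

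Theorem \ref{thm:singular} and Corollary \ref{cor:strip} now follow from Theorem \ref{thm:general} and Lemma \ref{lem:support}. Theorem \ref{thm:eig} is the special case of Theorem \ref{thm:singular} in which $E$ is an eigenvalue. Corollary \ref{cor:decay} follows by applying Lemma \ref{lem:baire} to the eigenspace, and it implies Corollary \ref{cor:bernoulli}.

\begin{proof}[Proof of Corollary \ref{cor:conductance}]
The operator is of Anderson type, with $J$ the set of edges and $\varphi_{\{x,y\}}=\delta_x-\delta_y$. As in Lemma \ref{lem:support}, for $\Pi$-almost every $E$ the space $S(E)$ is nonzero and consists of pointwise solutions. Since the weights are positive, the argument given there also shows that no nonzero solution is finitely supported.

Suppose that $\supp S(E)$ is finite, and take a nonzero $\psi\in S(E)$. As $d\geq2$, the function $\psi$ equals a constant $c$ outside a finite set, and necessarily $c\neq0$. The equation at a distant site gives $E=0$. But $0$ is not an eigenvalue, because $\ip{\psi}{H\psi}=0$ forces an element of $\ell^2(\Z^d)$ to be constant. Thus $\Pi(\{0\})=0$, and the support is infinite for $\Pi$-almost every $E$. Theorem \ref{thm:general} completes the proof.
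\end{proof}

\subsection{Controllability}

\begin{proof}[Proof of Corollary \ref{cor:control}]
Condition on $V$. By Corollary \ref{cor:decay}, the spectral subspace of $I$ almost surely has an orthonormal basis of eigenfunctions $\psi_n$ with distinct eigenvalues $E_n$. We may take the $\psi_n$ real. Each has infinite support by Lemma \ref{lem:support}.

Fix $n$ and $m$, choose $m$ points in the support of $\psi_n$, and condition on the signs at all other points. The Littlewood--Offord inequality of Erd\H{o}s \cite{Erdos} gives
\[
 \Prob\Big(\sum_x\xi_xa_x\psi_n(x)=0\ \Big|\ V\Big)\leq2^{-m}\binom{m}{\lfloor m/2\rfloor}.
\]
Letting $m\to\infty$, we see that almost surely $\ip{\psi_n}{b}\neq0$ for all $n$. The cyclic subspace of the projection of $b$ then contains the vector $\1_{\{E_n\}}(H)b=\ip{\psi_n}{b}\psi_n$ for every $n$. It is therefore the whole spectral subspace of $I$.
\end{proof}

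\appendix

\section{Measurability}\label{app:meas}

We check that $U$, $U_D$ and $Q$ are Borel functions of $\omega$ when $g$ has finitely supported entries. Let $P_\omega$ be the full spectral measure of $H(\omega)$. Choose positive summable weights $(c_x)$, and put
\[
 \mu_\omega=\sum_xc_x\ip{\delta_x}{P_\omega(\cdot)\delta_x}.
\]
By Stone's formula, $\omega\mapsto\ip{\delta_x}{P_\omega(I)\delta_y}$ is Borel for every interval $I$.

Let $I_n(E)$ be the dyadic interval of length $2^{-n}$ that contains $E$. By dyadic differentiation of measures, the set of $E$ with $2^n\mu_\omega(I_n(E))\to\infty$ is Lebesgue null and carries the singular part of $\mu_\omega$. We take $\nu$ to be the restriction of $\mu_\omega$ to this set. Then
\[
 M(E)_{xy}=\lim_{n\to\infty}\frac{\ip{\delta_x}{P_\omega(I_n(E))\delta_y}}{\mu_\omega(I_n(E))}
\]
for $\nu$-almost every $E$, which provides a version of $M$ that is jointly Borel in $(\omega,E)$.

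The dimension of $S(E)$ is determined by the minors of $M(E)$, and its support by the numbers $\ip{\varphi_j}{M(E)\varphi_j}$. All the integrands are therefore jointly Borel, and their integrals against the Borel kernel $\mu_\omega$ are Borel in $\omega$.

\end{document}
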